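\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Mob}{\mathrm{Mob}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

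\begin{document}

\begin{center}
{\LARGE\bf Positive energy representations of the Weil--Petersson group: Harmonic cocycle and optimal regularity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\textbf{\large Abstract}
\end{center}

Let $c>0$. We determine how much regularity is needed by the positive energy representations of the diffeomorphism group of the circle with central charge $c$. Each of them extends continuously to the Weil--Petersson group, which consists of the absolutely continuous homeomorphisms $\ga$ with $\log\ga'\in H^{1/2}$. The extension identifies this group with the closure of the original image, so no further extension by continuity exists. The obstruction is the cocycle which records the change of the two-dimensional Green function. We also prove that the energy-momentum tensor is essentially self-adjoint on the optimal space $H^{3/2}$ of test functions. Every conformal net is covariant under the Weil--Petersson group, and the soliton defined by a homeomorphism with one singular point is trivial exactly when the homeomorphism belongs to this group.

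\tableofcontents

\begin{center}
\textbf{\large Introduction}
\end{center}

The unitary positive energy representations of the Virasoro algebra integrate to projective representations of the group $\Diff$ of orientation-preserving smooth diffeomorphisms of the circle \cite{GW,TL}. They provide the symmetry of every unitary chiral conformal field theory. Non-smooth transformations enter this theory naturally, for instance in the uniqueness theorem for the diffeomorphism symmetry \cite{CW} and in the construction of solitons \cite{DIT}. Carpi, Del Vecchio, Iovieno and Tanimoto proved that every positive energy representation extends to the diffeomorphisms of Sobolev class $H^s$ with $s>3$, and they asked how far the regularity can be lowered without losing a continuous extension \cite{CDIT}. We answer this question completely.

Our starting point is an idea of Moriwaki \cite{Mo}. A conformal embedding $\phi$ of planar domains does not preserve the Green function $-(2\pi)^{-1}\log|z-w|$ of the free scalar field. The defect is the \emph{harmonic cocycle}
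\begin{align}
H_\phi(z,w)=\log\frac{|\phi(z)-\phi(w)|}{|z-w|}-\frac12\log|\phi'(z)\phi'(w)|.
\label{eq_intro_H}
\end{align}
It acts on the observables through the exponential of a second-order operator, and it accounts for the central charge $c=1$. We apply this to maps of the circle and ask when the exponential has finite norm in the Hilbert Fock space. This question about one free field turns out to decide the problem for every central charge.

Let $\WP$ be the \emph{Weil--Petersson group} of absolutely continuous homeomorphisms $\ga$ with $\log\ga'\in H^{1/2}$. Let $U:\Diff\to\PU(\cK)$ be any positive energy representation with $c>0$. We prove the following.
\begin{enumerate}
\item
$U$ extends to an isomorphism of topological groups from $\WP$ onto the closure of $U(\Diff)$. If $\ga_n\in\Diff$ converge uniformly to a homeomorphism outside $\WP$, then $U(\ga_n)$ tends weakly to zero (Theorems \ref{thm_extension} and \ref{thm_maximal}).
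\item
The smeared energy-momentum tensor $T(f)$ is essentially self-adjoint on the finite energy vectors for every real $f\in H^{3/2}$, and it generates the flow of $f$. The space $H^{3/2}$ cannot be enlarged (Theorem \ref{thm_sa}).
\item
Every conformal net is $\WP$-covariant. If $\ga$ and $\phi$ are homeomorphisms which fix a point and are diffeomorphisms away from it, then the associated solitons are equivalent if and only if $\ga\phi^{-1}\in\WP$ (Theorems \ref{thm_net} and \ref{thm_soliton}).
\end{enumerate}

To our knowledge, the best earlier results are the following. For general representations, the extension was known for $s>3$ \cite{CDIT}, and for vacuum representations with integral central charge it was known for $s>2$ \cite{DIT}. Result (1) covers all $s>3/2$, which is the whole range in which the Sobolev diffeomorphism groups are defined. For the free boson itself, the role of $\WP$ can be read off from Shale's criterion and the theory of the universal period map \cite{Shale,Segal,NS,TT,Shen}; we use this case as an input. Self-adjointness was proved by Carpi and Weiner under the stronger condition $\sum|n|^{3/2}|\hat f_n|<\infty$ \cite{CW}. In \cite{DIT}, the solitons were distinguished for homeomorphisms which are smooth up to the singular point from either side.

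\vspace{3mm}
\begin{center}
{0.1. \bf Extension to the Weil--Petersson group}
\end{center}

The infinitesimal form of \eqref{eq_intro_H} is the Gelfand--Fuchs cocycle \cite{Mo}. It gives $\norm{T(f)\Om}^2=\frac{c}{12}\sum_{n>0}(n^3-n)|\hat f_n|^2$ for the vacuum vector $\Om$, and this is the Weil--Petersson norm of $f$. We integrate the corresponding bound for a fixed finite energy vector along the path on which $\log\ga'$ varies linearly. Only the length of the path for the right-invariant $H^{3/2}$ metric enters. We never need to control the energy of a transformed vector, and this is why no derivatives are lost.

\vspace{3mm}
\begin{center}
{0.2. \bf Harmonic cocycle and central charge}
\end{center}

The cocycle $H_\ga$ defines an operator on the one-particle space of the free field, and a Fredholm determinant built from it defines a number $S(\ga)\geq0$. For a unit lowest weight vector $v$ of any weight, we show that
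\[
|\langle v,U(\ga)v\rangle|\leq e^{-cS(\ga)/4},
\]
with equality for the vacuum. For smooth $\ga$, expressions for these matrix coefficients go back to Kirillov--Yuriev and Neretin \cite{KY,Ne}; see also \cite{AST}. We give a short proof on all of $\WP$ by tensor powers. This inequality is the source of the maximality statement in (1) and of the necessity in (3).

\vspace{3mm}
\begin{center}
{0.3. \bf Energy-momentum tensor and solitons}
\end{center}

A function in $H^{3/2}$ need not be Lipschitz, and the usual commutator estimates for $T(f)$ fail. As in \cite{CW}, we use an energy cutoff. The quantum energy inequality of Fewster and Hollands \cite{FH}, applied to each dyadic block of $f$, shows that the commutator with a cutoff at energy $K$ is $O(\sqrt{\log K})$. This growth is slow enough to exclude deficiency vectors. For solitons, a unitary equivalence forces $S$ to be bounded on a conjugate of the dilation group, and magnifying at a smooth point then recovers $\ga$.

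The paper is arranged as follows. Section \ref{sec_setting} introduces the groups and the representations. Section \ref{sec_construction} constructs the extension and proves its maximality. Section \ref{sec_fields} treats the energy-momentum tensor and conformal nets. Appendix \ref{sec_app} lists the facts on Polish groups that we use.

\section{Geometric and algebraic settings}\label{sec_setting}
This section fixes notation and recalls known results. We identify $S^1$ with $\R/2\pi\Z$ by $z=e^{ix}$, and $\hat u_n$ denotes the $n$-th Fourier coefficient of $u$. All homeomorphisms preserve orientation. They form a group $\Homeo$, with the topology of uniform convergence, and $\Mob\subset\Diff$ is the M\"obius subgroup. Hilbert spaces are separable.

\subsection{The Weil--Petersson group}
Let $\cH$ be the Hilbert space of real functions on $S^1$, modulo constants, with
\[
\norm{u}^2=\sum_{n\geq1}n|\hat u_n|^2<\infty.
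\]
Let $J$ be the Hilbert transform on $\cH$. An invertible operator $R$ on $\cH$ is \emph{symplectic} if $R^*JR=J$. In this case $\norm{R^{-1}}=\norm{R}$. We call a family of homeomorphisms \emph{uniformly quasisymmetric} if its members have $K$-quasiconformal extensions to the disk with a common $K$.

\begin{prop}[\cite{BA,NS}]\label{prop_qs}
\begin{enumerate}
\item
For a quasisymmetric $\ga$, the formula $R_\ga u=u\circ\ga^{-1}$ defines a symplectic operator on $\cH$. It commutes with $J$ if and only if $\ga\in\Mob$.
\item
A family is uniformly quasisymmetric if and only if the norms $\norm{R_\ga}$ are bounded. This holds if there is $M$ such that $|\ga(I)|\leq M|\ga(I_1)|$ for all members $\ga$, all arcs $I$ and both halves $I_1$ of $I$.
\item
A uniformly quasisymmetric sequence has a subsequence which converges either uniformly to a quasisymmetric homeomorphism, or pointwise to a constant outside one point. The second case does not occur if the maps fix three given points.
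\end{enumerate}
\end{prop}

\begin{dfn}
Let $\WP$ be the set of absolutely continuous $\ga\in\Homeo$ with $\log\ga'\in\cH$, equipped with the metric
\[
\rho(\ga,\phi)=\mathrm{dist}(\ga(0),\phi(0))+\norm{\log\ga'-\log\phi'}.
\]
\end{dfn}
By Shen's theorem \cite{Shen}, this is the class studied by Takhtajan and Teo \cite{TT}. The next lemma is essentially contained in these two papers. We prove it in the form we need.

\begin{lem}\label{lem_group}
\begin{enumerate}
\item
Every $\ga\in\WP$ is quasisymmetric, and $\norm{R_\ga}$ is bounded in terms of $\norm{\log\ga'}$.
\item
$\WP$ is a Polish group in which $\Diff$ is dense. If $\ga_n\to\ga$ in $\WP$, then $\ga_n\to\ga$ uniformly and $R_{\ga_n}\to R_\ga$ strongly.
\end{enumerate}
\end{lem}
\begin{proof}
We use the Lebedev--Milin inequality (see \cite[Chapter 5]{Du})
\begin{align}
\frac1{2\pi}\int e^u\,dx\leq\exp(\hat u_0+\norm{u}^2).\label{eq_LM}
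\end{align}
Set $u=\log\ga'$. Applying \eqref{eq_LM} to $\pm u\circ m$ with $m\in\Mob$, we see that the product of the Poisson integrals of $e^u$ and $e^{-u}$ is at most $e^{2\norm u^2}$. Hence
$|\ga(I)|\int_I e^{-u}\leq Ce^{2\norm u^2}|I|^2$ for every arc $I$. If $I_1$ is a half of $I$, the Cauchy--Schwarz inequality gives $|I|^2/4\leq|\ga(I_1)|\int_Ie^{-u}$. Thus $|\ga(I)|\leq4Ce^{2\norm u^2}|\ga(I_1)|$, which proves (1).

By \eqref{eq_LM}, each class in $\cH$ has a unique representative $u$ with $\int e^u=2\pi$. So $\ga\mapsto(\ga(0),\log\ga')$ identifies $\WP$ with $S^1\times\cH$. In particular, $\WP$ is complete and separable, and $\Diff$ is dense. The chain rule gives
\begin{align}
\log(\ga\phi)'=R_\phi^{-1}\log\ga'+\log\phi',\qquad \log(\ga^{-1})'=-R_\ga\log\ga',\label{eq_chain}
\end{align}
so $\WP$ is a group. Let $\ga_n\to\ga$. By \eqref{eq_LM}, the derivatives $\ga_n'$ are bounded in every $L^p$ with $p<\infty$, and they converge to $\ga'$ in $L^2$. Hence $\ga_n\to\ga$ uniformly, and $w\circ\ga_n\to w\circ\ga$ in $H^1$ for smooth $w$. Together with (1), this shows $R_{\ga_n}^{-1}\to R_\ga^{-1}$, and then $R_{\ga_n}\to R_\ga$, strongly. By \eqref{eq_chain}, the group operations are continuous.
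\end{proof}

\begin{lem}\label{lem_local}
\begin{enumerate}
\item
Let $\ga\in\WP$ be the identity on an open interval $I$, and let $I_0$ be an interval with $\overline{I_0}\subset I$. Then $\ga$ is a limit in $\WP$ of diffeomorphisms which are the identity on $I_0$.
\item
If $\ga\in\Diff$ fixes $p$, then it is a limit in $\WP$ of diffeomorphisms which are the identity near $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $u=\log\ga'$. There are smooth $u_k\to u$ in $H^{1/2}$ which vanish on $I_0$, respectively near $p$. In case (1), mollify $u$. In case (2), take $u_k=(1-\eta_k)u$, where $\eta_k$ is smooth, equals $1$ near $p$ and tends to $0$ in $H^{1/2}$. Such functions exist because a point has zero logarithmic capacity. Fix a nonzero smooth $\chi\geq0$ supported away from $\overline{I_0}$, respectively $p$. The functions $t\mapsto\int e^{u_k+t\chi}$ converge to a strictly increasing function whose value at $0$ is $2\pi$. So, for large $k$, there are $t_k\to0$ with $\int e^{u_k+t_k\chi}=2\pi$. The maps $x\mapsto x_0+\int_{x_0}^xe^{u_k+t_k\chi}$, with $x_0\in I_0$ or $x_0=p$, have the required properties.
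\end{proof}

\subsection{Positive energy representations}
Let $L(c,h)$ be the Hilbert space completion of the irreducible unitary lowest weight module for
\[
[L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\delta_{m+n,0},\qquad L_n^*=L_{-n},
\]
with lowest weight $h$, whenever this module exists. It exists for all $c\geq1$ and $h\geq0$ \cite{KR}. We write $v_{c,h}$ for a unit lowest weight vector.

\begin{dfn}
A {\bf positive energy representation} with central charge $c>0$ is a nonzero countable orthogonal sum $\cK=\bigoplus_iL(c,h_i)$ with $h_i-h_j\in\Z$. The algebraic sum of the eigenspaces of $L_0$ is denoted by $\cK^\fin$.
\end{dfn}

For a real function $f$, set
\[
T(f)=\sum_{n\in\Z}\hat f_nL_n,\qquad \norm f_{3/2}^2=\sum_{n\in\Z}(1+|n|)^3|\hat f_n|^2.
\]
If $L_0v=kv$, then the vectors $L_nv$ are mutually orthogonal, and they satisfy $\norm{L_nv}\leq C(1+|n|)^{3/2}(1+k)\norm v$, where $C$ depends only on $c$ \cite{GW}. Therefore
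\begin{align}
\norm{T(f)v}\leq C(1+k)\norm f_{3/2}\norm v,\label{eq_energy}
\end{align}
and $T(f)$ is a symmetric operator on $\cK^\fin$ for every real $f\in H^{3/2}$. We write $\Exp(f)$ for the time-one flow of $f\partial_x$.

\begin{prop}[\cite{GW,TL}]\label{prop_GW}
For smooth real $f$, the operator $T(f)$ is essentially self-adjoint. There is a unique homomorphism $U:\Diff\to\PU(\cK)$, continuous for the $C^\infty$ topology, such that $U(\Exp f)=[e^{iT(f)}]$. Each summand $L(c,h_i)$ is invariant and irreducible.
\end{prop}
Conversely, every nontrivial continuous projective unitary representation of $\Diff$ in which the generator of rotations is bounded below has this form \cite{Ca,CDIT}. In expressions which do not depend on a phase, $U(\ga)$ also denotes a unitary representative.

\section{Construction of the extended representation}\label{sec_construction}
In Section \ref{sec_paths} we extend $U$ to $\WP$. In Section \ref{sec_cocycle} we bound its matrix coefficients by the harmonic cocycle, and in Section \ref{sec_maximal} we deduce that the extension is maximal.

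\subsection{Paths of diffeomorphisms and finite energy vectors}\label{sec_paths}
Let $\ga\in\Diff$, set $u=\log\ga'$, and assume $\norm u\leq1$. Lift $\ga$ to $\R$ so that $|\ga(0)|\leq\pi$. For $0\leq t\leq1$, define
\[
\ga_t(x)=t\ga(0)+\int_0^xe^{tu(y)-a_t}\,dy,\qquad e^{a_t}=\frac1{2\pi}\int_0^{2\pi}e^{tu}.
\]
This is a smooth path in $\Diff$ from $\id$ to $\ga$. Its velocity field $f_t=(\partial_t\ga_t)\circ\ga_t^{-1}$ satisfies
\[
f_t'\circ\ga_t=\partial_t\log\ga_t'=u-\dot a_t,\qquad f_t(\ga_t(0))=\ga(0).
\]
Thus $f_t'=R_{\ga_t}u$ in $\cH$. Since $\norm{\log\ga_t'}\leq1$, Lemma \ref{lem_group} (1) gives $\norm{f_t'}\leq C\norm u$. This controls the nonzero Fourier coefficients of $f_t$, and the value at $\ga_t(0)$ then controls its mean. Hence
\begin{align}
\norm{f_t}_{3/2}\leq C\rho(\ga,\id).\label{eq_speed}
\end{align}

\begin{lem}\label{lem_lipschitz}
If $\ga\in\Diff$ and $\norm{\log\ga'}\leq1$, then $U(\ga)$ has a unitary representative $V$ such that
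\[
\norm{Vv-v}\leq C(1+k)\rho(\ga,\id)\norm v\qquad\text{whenever }L_0v=kv.
\]
\end{lem}
\begin{proof}
Set $g_j=N^{-1}f_{j/N}$ and $V_N=e^{iT(g_N)}\cdots e^{iT(g_1)}$. For unitaries $X$ and $Y$, we have $\norm{XYv-v}\leq\norm{Xv-v}+\norm{Yv-v}$. So \eqref{eq_energy} and \eqref{eq_speed} give
\[
\norm{V_Nv-v}\leq\sum_{j=1}^N\norm{T(g_j)v}\leq C(1+k)\rho(\ga,\id)\norm v.
\]
The operator $V_N$ represents $U(\Exp g_N\circ\dots\circ\Exp g_1)$. This product is the flow of a vector field which is piecewise constant in time and converges to $f_t$ in every $C^r$, uniformly in $t$. It therefore tends to $\ga$ in $C^\infty$, and $[V_N]\to U(\ga)$. Along a subsequence, $V_N$ converges strongly to a representative $V$ of $U(\ga)$.
\end{proof}

By Lemma \ref{lem_lipschitz}, the homomorphism $U$ is continuous at the identity for the topology which $\Diff$ inherits from $\WP$. It is therefore continuous for this topology. Lemma \ref{lem_group} (2) and Proposition \ref{prop_polish} (1) now give:

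\begin{thm}\label{thm_extension}
Every positive energy representation extends uniquely to a continuous homomorphism $U:\WP\to\PU(\cK)$.
\end{thm}

\subsection{Harmonic cocycle and vacuum amplitudes}\label{sec_cocycle}
The norm of $\cH$ is given by the Green function. Indeed, for smooth $u$,
\[
\norm u^2=-\frac1{4\pi^2}\iint_{S^1\times S^1}\log|z-w|\,du(z)\,du(w).
\]
For a quasisymmetric $\ga$, set $A_\ga=R_\ga^*R_\ga-1$. If $\ga$ is smooth, a change of variables gives
\[
(u,A_\ga u)=-\frac1{4\pi^2}\iint_{S^1\times S^1}H_\ga(z,w)\,du(z)\,du(w).
\]
The terms of \eqref{eq_intro_H} which depend on one variable drop out, since $\int du=0$. Thus $A_\ga$ is the operator defined by the harmonic cocycle. The cocycle identity becomes $A_{\ga\phi}=A_\phi+R_\phi^*A_\ga R_\phi$. Writing $\norm{\cdot}_2$ for the Hilbert--Schmidt norm, we obtain
\begin{align}
1+\norm{A_{\ga\phi}}_2\leq(1+\norm{A_\ga}_2)(1+\norm{A_\phi}_2).\label{eq_submult}
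\end{align}
Since $R_\ga$ is symplectic, its part which anticommutes with $J$ is
\begin{align}
b_\ga=\tfrac12(R_\ga+JR_\ga J)=\tfrac12(R_\ga^*)^{-1}A_\ga.\label{eq_b}
\end{align}

\begin{prop}[\cite{TT,HS,Shen}]\label{prop_HS}
A quasisymmetric $\ga$ belongs to $\WP$ if and only if $b_\ga$ is a Hilbert--Schmidt operator.
\end{prop}

For $\ga\in\WP$, set
\[
S(\ga)=\tfrac12\log\det(1+b_\ga^*b_\ga)=\tfrac12\log\det\Bigl(1+\frac{A_\ga^2}{4(1+A_\ga)}\Bigr),
\]
where the determinant is taken over $\R$. Then $S(m\ga m')=S(\ga)$ for $m,m'\in\Mob$. The operator $a=R_\ga-b_\ga$ satisfies $a^*a=1+b_\ga^*b_\ga$. Hence
\begin{align}
\norm{R_\ga}\leq1+2\norm{b_\ga}_2,\qquad \tfrac12\log(1+\norm{b_\ga}_2^2)\leq S(\ga)\leq\tfrac12\norm{b_\ga}_2^2.\label{eq_compare}
\end{align}
We also have $\norm{R_\ga}^2\leq1+\norm{A_\ga}_2$. In view of \eqref{eq_b}, if one of $S(\ga)$, $\norm{b_\ga}_2$ and $\norm{A_\ga}_2$ is bounded along a sequence, then so are the other two.

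\begin{lem}\label{lem_lsc}
Let $\ga_n\in\WP$ converge uniformly to $\ga\in\Homeo$, and assume that $S(\ga_n)$ is bounded. Then $\ga\in\WP$, $R_{\ga_n}\to R_\ga$ weakly, and $\norm{b_\ga}_2\leq\liminf\norm{b_{\ga_n}}_2$.
\end{lem}
\begin{proof}
By \eqref{eq_compare} and Proposition \ref{prop_qs}, the $R_{\ga_n}$ are bounded and $\ga$ is quasisymmetric. For smooth $u$, the functions $u\circ\ga_n^{-1}$ converge uniformly to $u\circ\ga^{-1}$. So $R_{\ga_n}\to R_\ga$ weakly, and $b_{\ga_n}\to b_\ga$ weakly by the first formula in \eqref{eq_b}. Apply Fatou's lemma to the matrix entries, and then Proposition \ref{prop_HS}.
\end{proof}

Let $\cF$ be the Hilbert Fock space over the complex Hilbert space $(\cH,J)$, with vacuum $\Om$. The Weyl operators $W(u)$ depend strongly continuously on $u\in\cH$ and act irreducibly. The vectors $W(u)\Om$ are total, and
\begin{align}
|\langle W(u)\Om,W(w)\Om\rangle|=e^{-\norm{u-w}^2/2}.\label{eq_weyl}
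\end{align}
A unitary $V$ \emph{implements} a symplectic operator $R$ if $VW(u)V^*=W(Ru)$ for all $u$.

\begin{prop}[\cite{Shale,Be,Segal}]\label{prop_fock}
\begin{enumerate}
\item
A symplectic operator $R$ is implemented by some $V$ if and only if $b=\frac12(R+JRJ)$ is Hilbert--Schmidt. In this case $|\langle\Om,V\Om\rangle|=\det(1+b^*b)^{-1/8}$, with the determinant taken over $\R$.
\item
The Sugawara operators make $\cF$ a positive energy representation with $c=1$, in which $\Om$ generates $L(1,0)$. The integrated representation $\Ga$ implements $R_\ga$ for every $\ga\in\Diff$.
\end{enumerate}
\end{prop}
By Theorem \ref{thm_extension} and Lemma \ref{lem_group} (2), $\Ga$ extends to $\WP$, and $\Ga(\ga)$ still implements $R_\ga$.

\begin{rem}
The vector $\Ga(\ga)\Om$ is a multiple of the exponential of a quadratic element of $\cF$, whose coefficients form a Grunsky matrix. It is the unitary counterpart of the exponential of the cocycle in \cite{Mo}, and the norm of this exponential is $e^{S(\ga)/4}$. Moreover, $12S(\ga)$ is the Loewner energy of the curve with welding $\ga$ \cite{TT,Wa}; see \cite{FVW} for a recent study of this energy. We will not use these identifications.
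\end{rem}

For $\ga\in\WP$, set $\Phi_{c,h}(\ga)=|\langle v_{c,h},U(\ga)v_{c,h}\rangle|\leq1$. Proposition \ref{prop_fock} says that $\Phi_{1,0}=e^{-S/4}$.

The tensor product $L(c,h)\otimes L(c',h')$ is a positive energy representation with central charge $c+c'$. By the uniqueness statements in Proposition \ref{prop_GW} and Theorem \ref{thm_extension}, the group $\WP$ acts on it by the tensor product of the two representations. The vector $v_{c,h}\otimes v_{c',h'}$ generates a copy of $L(c+c',h+h')$. Hence
\[
\Phi_{c+c',h+h'}=\Phi_{c,h}\Phi_{c',h'}.
\]
For a large integer $N$, write $Nc=M+c'$ with $M\in\Z$ and $1\leq c'<2$. The module $L(c',Nh)$ exists, so
\[
\Phi_{c,h}^N=\Phi_{Nc,Nh}=\Phi_{1,0}^M\,\Phi_{c',Nh}\leq e^{-MS/4}.
\]
If $h=0$, we may also write $Nc+c''=M'$ with $M'\in\Z$ and $1\leq c''<2$, and then
\[
\Phi_{c,0}^N\geq\Phi_{c,0}^N\,\Phi_{c'',0}=e^{-M'S/4}.
\]
Both $M/N$ and $M'/N$ tend to $c$ as $N\to\infty$. This proves:

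\begin{prop}\label{prop_amplitude}
For every $L(c,h)$ with $c>0$ and every $\ga\in\WP$,
\[
\Phi_{c,h}(\ga)\leq e^{-cS(\ga)/4},
\]
with equality if $h=0$.
\end{prop}

\begin{cor}\label{cor_null}
If $\ga_n\in\WP$ and $S(\ga_n)\to\infty$, then $U(\ga_n)\to0$ weakly in every positive energy representation.
\end{cor}
\begin{proof}
The summands $L(c,h)$ are invariant, so it suffices to treat one of them. The vectors $U(\phi)v_{c,h}$ with $\phi\in\Diff$ are total in it, and
\[
|\langle U(\phi)v_{c,h},U(\ga_n)U(\psi)v_{c,h}\rangle|\leq e^{-cS(\phi^{-1}\ga_n\psi)/4}.
\]
If $S(\phi^{-1}\ga_n\psi)$ were bounded along a subsequence, then $S(\ga_n)$ would be bounded along it, by \eqref{eq_submult}. So the right-hand side tends to zero.
\end{proof}

\subsection{Maximality of the extension}\label{sec_maximal}
We treat the free field first, and then transfer the result to all central charges by Proposition \ref{prop_amplitude}.

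\begin{lem}\label{lem_fock_closed}
The map $\Ga:\WP\to\PU(\cF)$ is a homeomorphism onto its image.
\end{lem}
\begin{proof}
The map is injective, because $\Ga(\ga)$ determines $R_\ga$ and $R_\ga$ determines $\ga$. By Proposition \ref{prop_polish} (2), it suffices to show that the image is closed.

Let $\Ga(\ga_n)\to[V]$. Then $W(R_{\ga_n}u)\to VW(u)V^*$ strongly, and \eqref{eq_weyl} shows that $R_{\ga_n}u$ is a Cauchy sequence. The same holds for $R_{\ga_n}^{-1}u$. So the $R_{\ga_n}$ are bounded and converge strongly to an invertible symplectic operator $R$, which is implemented by $V$. Apply Proposition \ref{prop_qs} (3) to the maps $\ga_n^{-1}$. If a subsequence converged to a constant outside one point, then $R_{\ga_n}$ would tend weakly to zero along it, which is impossible. Hence a subsequence of $\ga_n$ converges uniformly to a quasisymmetric $\ga$, and $R=R_\ga$. Propositions \ref{prop_fock} (1) and \ref{prop_HS} give $\ga\in\WP$. Since the Weyl operators act irreducibly, $[V]=\Ga(\ga)$.
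\end{proof}

\begin{thm}\label{thm_maximal}
Let $U$ be any positive energy representation with $c>0$.
\begin{enumerate}
\item
$U$ is an isomorphism of topological groups from $\WP$ onto the closure of $U(\Diff)$ in $\PU(\cK)$.
\item
If $\ga_n\in\WP$ converge uniformly to $\ga\in\Homeo\setminus\WP$, then $U(\ga_n)\to0$ weakly.
\end{enumerate}
\end{thm}
\begin{proof}
In (2), Lemma \ref{lem_lsc} shows that $S(\ga_n)\to\infty$, and Corollary \ref{cor_null} applies.

For (1), assume that $U(\ga_n)\to1$. We show that $\ga_n\to\id$ in $\WP$. Fix a summand $L(c,h)$. Since $\Phi_{c,h}(\ga_n)\to1$, Proposition \ref{prop_amplitude} gives $S(\ga_n)\to0$. Write $\ga_n=m_n\phi_n$, where $m_n\in\Mob$ and $\phi_n$ fixes three given points. Then $S(\phi_n)\to0$. By \eqref{eq_compare}, we have $\norm{b_{\phi_n}}_2\to0$ and $\limsup\norm{R_{\phi_n}}\leq1$.

By Proposition \ref{prop_qs} (3), the sequence $\phi_n$ is precompact in $\Homeo$. By Lemma \ref{lem_lsc}, each limit point $\phi$ has $b_\phi=0$. It is therefore a M\"obius map fixing three points, that is, the identity. So $R_{\phi_n}\to1$ weakly, and the bound on the norms makes this convergence strong. Choose representatives with $\langle\Om,\Ga(\phi_n)\Om\rangle=e^{-S(\phi_n)/4}$. Then $\Ga(\phi_n)\Om\to\Om$, and
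\[
\Ga(\phi_n)W(u)\Om=W(R_{\phi_n}u)\Ga(\phi_n)\Om\longrightarrow W(u)\Om.
\]
Thus $\Ga(\phi_n)\to1$, and $\phi_n\to\id$ in $\WP$ by Lemma \ref{lem_fock_closed}.

It follows that $U(m_n)\to1$. The space $L(c,h)$ contains a unit vector $w$ with $L_1w=0$ and $L_0w=kw$ for some $k>0$. Indeed, take $v_{c,h}$ if $h>0$, and a multiple of $L_{-2}v_{c,0}$ if $h=0$. Regarding $m\in\Mob$ as a map of the unit disk, we have the standard $\mathfrak{sl}_2$ formula
\[
|\langle w,U(m)w\rangle|=(1-|m(0)|^2)^k.
\]
So the $m_n$ stay in a compact subset of $\Mob$, and each limit point lies in the kernel of $U|_\Mob$. The same formula shows that this kernel is a proper subgroup. It is trivial because $\Mob$ is simple. Hence $m_n\to\id$, and $\ga_n\to\id$ in $\WP$.

We conclude that $U$ is injective and is a homeomorphism onto its image. The image is closed by Proposition \ref{prop_polish} (3), and $U(\Diff)$ is dense in it.
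\end{proof}

\begin{cor}\label{cor_answer}
Let $G\subset\Homeo$ be a topological group which contains $\Diff$ as a dense subgroup, and whose topology is at least as fine as uniform convergence. Then $U$ extends continuously from $\Diff$ to $G$ if and only if $G\subset\WP$ and the inclusion is continuous.
\end{cor}
\begin{proof}
Sufficiency is Theorem \ref{thm_extension}. Conversely, a continuous extension takes values in $U(\WP)$. Composing it with $U^{-1}$ gives a continuous map $G\to\WP$ which is the identity on $\Diff$. By density, this map is the inclusion.
\end{proof}

\begin{rem}
In particular, $U$ extends continuously to the Sobolev diffeomorphisms of class $H^s$ for every $s>3/2$, and to those of class $C^{1,\alpha}$ for every $\alpha>1/2$. It has no continuous extension to the $C^1$ diffeomorphisms. For example, a map with $\log\ga'=\sum_{j\geq1}2^{-j/2}\cos(2^jx)+\mathrm{const}$ is of class $C^{1,1/2}$ and lies outside $\WP$.
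\end{rem}

\section{Energy-momentum tensor and conformal nets}\label{sec_fields}
Section \ref{sec_sa} proves the infinitesimal version of Theorem \ref{thm_extension}. Section \ref{sec_net} gives the covariance of conformal nets. In Section \ref{sec_soliton} we show that $\WP$ also appears in a problem whose statement involves no topology on the homeomorphisms.

\subsection{Self-adjointness on $H^{3/2}$}\label{sec_sa}
We use the quantum energy inequality of Fewster and Hollands \cite{FH} in its form on the circle. For smooth $g>0$,
\begin{align}
T(g)\geq-\frac c{48\pi}\int_0^{2\pi}\frac{(g')^2}g\,dx\qquad\text{on }\cK^\fin.\label{eq_QEI}
\end{align}
To recall the reason, let $\lambda\leq\hat g_0$ be the harmonic mean of $g$ and choose $\ga\in\Diff$ with $\ga'=\lambda/g$. By the Schwarzian transformation law, $U(\ga)T(g)U(\ga)^*$ is the sum of $\lambda L_0+\frac c{24}(\hat g_0-\lambda)$ and the right-hand side of \eqref{eq_QEI}.

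Let $P_K$ be the spectral projection of $L_0$ for $[0,K]$. A \emph{block at scale} $N\geq1$ is a real trigonometric polynomial whose frequencies satisfy $N\leq|n|<2N$. Below, $C$ depends only on $c$ and on a fixed cutoff function.

\begin{lem}\label{lem_block}
If $g$ is a block at scale $N$, then $\norm{T(g)P_K}\leq C(1+K/N)\norm g_{3/2}$.
\end{lem}
\begin{proof}
Set $\ep=\norm g_{3/2}$, and assume $\ep>0$. Then $\norm g_\infty\leq2\ep/N$ and $\int(g')^2\leq2\pi\ep^2/N$. Applying \eqref{eq_QEI} to $3\ep/N\pm g\geq\ep/N$ gives
\[
\pm T(g)\leq\ep\Bigl(\frac{3L_0}N+\frac c{24}\Bigr).
\]
This bounds the norm of the symmetric operator $P_{K+2N}T(g)P_{K+2N}$. The claim follows from $T(g)P_K=P_{K+2N}T(g)P_K$.
\end{proof}

Let $f\in H^{3/2}$ be real, and write $f=\hat f_0+\sum_{j\geq0}g_j$, where $g_j$ is a block at scale $2^j$. Let $K=2^m$, and set $f^{>}=\sum_{2^j\geq K/8}g_j$. Fix $\chi\in C_c^\infty((-2,2))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$. Set $\chi_K=\chi(L_0/K)$, and let $Q_K$ be the spectral projection of $L_0$ for $[K/2,3K]$.

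\begin{lem}\label{lem_commutator}
\begin{enumerate}
\item
$\norm{T(f^>)\chi_K}\leq C\norm{f^>}_{3/2}$.
\item
If $2^j<K/8$, then $X_j=[T(g_j),\chi_K]$ satisfies $X_j=Q_KX_jQ_K$ and $\norm{X_j}\leq C\norm{g_j}_{3/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $2^j\geq K/8$, Lemma \ref{lem_block} gives $\norm{T(g_j)P_{2K}}\leq C\norm{g_j}_{3/2}$. At most five of these indices have $2^j\leq2K$. For the others, the range of $T(g_j)P_{2K}$ lies in the spectral subspace of $L_0$ for $[2^j,3\cdot2^j]$. These subspaces are orthogonal for indices of the same parity. This proves (1).

In (2), set $N=2^j$. The operator $T(g_j)$ changes the energy by less than $K/4$, and $\chi(k/K)$ is constant for $0\leq k\leq K$ and for $k\geq2K$. Hence $X_j=Q_KX_jQ_K$. Write $\chi(y)=\int\check\chi(s)e^{isy}ds$. We have
\[
[T(g_j),e^{iaL_0}]=T\bigl(g_j-g_j(\cdot-a)\bigr)e^{iaL_0},
\]
and $g_j-g_j(\cdot-a)$ is a block at scale $N$ with norm at most $2N|a|\norm{g_j}_{3/2}$. Taking $a=s/K$ and using Lemma \ref{lem_block}, we get
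\[
\norm{X_j}\leq C\int|\check\chi(s)|\,\frac{N|s|}K\Bigl(1+\frac{3K}N\Bigr)ds\,\norm{g_j}_{3/2}\leq C\norm{g_j}_{3/2}.\qedhere
\]
\end{proof}

A function in $H^{3/2}$ has modulus of continuity $O(\delta\sqrt{\log(1/\delta)})$. By Osgood's criterion it has a unique flow $\Exp(tf)$, which is the uniform limit of the flows of its smooth approximations.

\begin{thm}\label{thm_sa}
Let $\cK$ be a positive energy representation with $c>0$.
\begin{enumerate}
\item
For every real $f\in H^{3/2}$, the operator $T(f)$ is essentially self-adjoint on $\cK^\fin$.
\item
For such $f$ and all $t\in\R$, we have $\Exp(tf)\in\WP$ and $U(\Exp(tf))=[e^{itT(f)}]$.
\item
If $f$ is a real distribution and $\sum\hat f_nL_nv$ converges for one eigenvector $v\neq0$ of $L_0$, then $f\in H^{3/2}$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume $T(f)^*\psi=\pm i\psi$. Since $\chi_K\psi\in\cK^\fin$, we have
\[
\langle\psi,\chi_K\psi\rangle=|\mathrm{Im}\langle\psi,T(f)\chi_K\psi\rangle|.
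\]
The term $\hat f_0L_0$ does not contribute to the imaginary part. A block with $2^j<K/8$ contributes at most $\frac12|\langle\psi,X_j\psi\rangle|$, and there are at most $m$ such blocks. By Lemma \ref{lem_commutator} and the Cauchy--Schwarz inequality,
\[
\langle\psi,\chi_K\psi\rangle\leq C\sqrt m\,\norm f_{3/2}\norm{Q_K\psi}^2+C\norm{f^>}_{3/2}\norm\psi^2.
\]
As $m\to\infty$, the left-hand side tends to $\norm\psi^2$ and the last term tends to zero. Moreover, $\sum_m\norm{Q_{2^m}\psi}^2\leq3\norm\psi^2$, so $\liminf\sqrt m\,\norm{Q_{2^m}\psi}^2=0$. Hence $\psi=0$, which proves (1).

Let $f_n\to f$ in $H^{3/2}$ with $f_n$ smooth and real. By \eqref{eq_energy}, $T(f_n)\to T(f)$ on the common core $\cK^\fin$. Thus $e^{itT(f_n)}\to e^{itT(f)}$ strongly \cite[Theorems VIII.21 and VIII.25]{RS}. By Theorem \ref{thm_maximal} (1), the maps $\Exp(tf_n)$ converge in $\WP$. Their limit is $\Exp(tf)$, and (2) follows.

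Finally, the vectors $L_nv$ are orthogonal, and the commutation relations give $\norm{L_{-n}v}^2\geq\frac c{12}(n^3-n)\norm v^2$ for $n>0$. This proves (3).
\end{proof}

The statement $\Exp(tf)\in\WP$ is known from Teichm\"uller theory \cite{ST}. Here it is obtained as a by-product.

\subsection{Covariance of conformal nets}\label{sec_net}
An interval is an open, connected, nonempty and nondense subset $I\subset S^1$, and $I'$ denotes the interior of its complement. A \emph{conformal net} consists of von Neumann algebras $\cA(I)$ on a positive energy representation $\cK$ with the following properties.
\begin{itemize}
\item
$\cA(I)$ increases with $I$, and the algebras of disjoint intervals commute.
\item
For $\ga\in\Diff$, we have $U(\ga)\cA(I)U(\ga)^*=\cA(\ga I)$. If $\ga$ is the identity on $I$, then $U(\ga)$ commutes with $\cA(I)$.
\item
The kernel of $L_0$ is spanned by a unit vector $\Om$, which is cyclic for the net.
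\end{itemize}
The vector $\Om$ is M\"obius invariant. It is standard that $\cA(I')=\cA(I)'$ and
\begin{align}
\cA(I)=\bigcap_{\overline I\subset I_1}\cA(I_1)=\bigvee_{\overline{I_0}\subset I}\cA(I_0);\label{eq_continuity}
\end{align}
see \cite[Chapter 3]{CKLW}.

\begin{thm}\label{thm_net}
Let $\cA$ be a conformal net and $\ga\in\WP$. Then $U(\ga)\cA(I)U(\ga)^*=\cA(\ga I)$ for every interval $I$. If $\ga$ is the identity on $I$, then $U(\ga)\in\cA(I')$.
\end{thm}
\begin{proof}
Take $\ga_n\in\Diff$ with $\ga_n\to\ga$ in $\WP$, and let $x\in\cA(I)$. If $\overline{\ga I}\subset I_1$, then $U(\ga_n)xU(\ga_n)^*\in\cA(I_1)$ for large $n$. Passing to the strong limit and using \eqref{eq_continuity}, we get $U(\ga)xU(\ga)^*\in\cA(\ga I)$. The same argument for $\ga^{-1}$ gives equality. If $\ga$ is the identity on $I$, Lemma \ref{lem_local} (1) shows that $U(\ga)$ commutes with $\cA(I_0)$ whenever $\overline{I_0}\subset I$. By \eqref{eq_continuity}, it lies in $\cA(I)'=\cA(I')$.
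\end{proof}
Combined with Theorem \ref{thm_sa}, this shows that the closure of $T(f)$ is affiliated with $\cA(I')$ whenever a real $f\in H^{3/2}$ vanishes on $I$.

\subsection{Solitons of singular diffeomorphisms}\label{sec_soliton}
Fix $p\in S^1$. Let $\mathcal D_p$ be the group of homeomorphisms which fix $p$ and restrict to smooth diffeomorphisms of $S^1\setminus\{p\}$. No further condition is imposed at $p$. For $\ga\in\mathcal D_p$ and an interval $I$ with $p\notin\overline I$, choose $\ga_I\in\Diff$ which agrees with $\ga$ near $\overline I$, and set
\[
\sigma_\ga(x)=U(\ga_I)xU(\ga_I)^*\qquad(x\in\cA(I)).
\]
This does not depend on the choices, and $\sigma_{\ga\phi}=\sigma_\ga\sigma_\phi$. The representation $\sigma_\ga$ of the net on $S^1\setminus\{p\}$ is the \emph{soliton} associated with $\ga$ (cf.\ \cite{DIT}). In particular, $\sigma_\id$ is the vacuum representation.

\begin{thm}\label{thm_soliton}
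Let $\cA$ be a conformal net and $\ga,\phi\in\mathcal D_p$. Then $\sigma_\ga$ and $\sigma_\phi$ are unitarily equivalent if and only if $\ga\phi^{-1}\in\WP$.
\end{thm}
\begin{proof}
Replacing $\ga$ by $\ga\phi^{-1}$, we may assume $\phi=\id$. If $\ga\in\WP$, then $U(\ga_I)^*U(\ga)$ commutes with $\cA(I)$ by Theorem \ref{thm_net}. So $U(\ga)$ gives the equivalence.

Conversely, let $V$ be a unitary with $VxV^*=\sigma_\ga(x)$ for all $x\in\cA(I)$ and all $I$ with $p\notin\overline I$. Let $\psi\in\Diff$ be the identity near $p$. Then $\psi$ is supported in such an interval $I$, and $U(\psi)\in\cA(I)$. Therefore, in $\PU(\cK)$,
\begin{align}
VU(\psi)V^*=U(\ga\psi\ga^{-1}).\label{eq_conj}
\end{align}
Let $g\in\Mob$ fix $p$. By Lemma \ref{lem_local} (2), it is a limit in $\WP$ of such maps $\psi_k$. By \eqref{eq_conj}, the sequence $U(\ga\psi_k\ga^{-1})$ converges to $VU(g)V^*$. Theorem \ref{thm_maximal} (1) shows that $\ga\psi_k\ga^{-1}$ converges in $\WP$, and its uniform limit is $\ga g\ga^{-1}$. Hence $\ga g\ga^{-1}\in\WP$, and \eqref{eq_conj} holds for $g$. In particular,
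\[
|\langle V\Om,U(\ga g\ga^{-1})V\Om\rangle|=1.
\]
By Corollary \ref{cor_null}, the numbers $S(\ga g\ga^{-1})$ are bounded uniformly in $g$.

Now identify $S^1\setminus\{p\}$ with $\R$ by a M\"obius coordinate $t$. Define $g_n,m_n\in\Mob$ by
\[
g_n(t)=t/n,\qquad m_n(t)=n\,\frac{t-\ga(0)}{\ga'(0)}.
\]
Then $m_n\ga g_n(t)\to t$ for every $t$. By monotonicity, the convergence is uniform on the circle. Thus $m_n\ga g_n\ga^{-1}\to\ga^{-1}$ uniformly, while $S(m_n\ga g_n\ga^{-1})=S(\ga g_n\ga^{-1})$ is bounded. Lemma \ref{lem_lsc} gives $\ga^{-1}\in\WP$.
\end{proof}

\begin{rem}
The criterion is not a condition on one-sided derivatives. Let $p$ be the point $x=0$. If $\log\ga'=\mathrm{sgn}(x)\,|\log|x||^{-1/2}$ near $p$, then $\ga$ is a $C^1$ diffeomorphism, but $\log\ga'\notin H^{1/2}$ and $\sigma_\ga$ is nontrivial. If $\log\ga'=|\log|x||^{1/3}$ near $p$, then $\ga$ is not even Lipschitz, but $\log\ga'\in H^{1/2}$ and $\sigma_\ga$ is equivalent to the vacuum.
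\end{rem}

\begin{rem}
One can also ask whether an arbitrary $\ga\in\Homeo$ must lie in $\WP$ as soon as some unitary maps each $\cA(I)$ onto $\cA(\ga I)$, with no hypothesis on how it acts on these algebras. We do not prove this.
\end{rem}

\appendix
\section{Remarks on Polish groups}\label{sec_app}
We collect three standard facts; see \cite[Chapter 2]{Gao}. The group $\PU(\cK)$ is the quotient of the unitary group, with the strong operator topology, by the scalars. It is a Polish group. A sequence converges in it if and only if suitable representatives converge strongly to a unitary.

\begin{prop}\label{prop_polish}
Let $G$ and $G'$ be Polish groups.
\begin{enumerate}
\item
A continuous homomorphism from a dense subgroup of $G$ to $G'$ extends uniquely to a continuous homomorphism $G\to G'$.
\item
A continuous bijective homomorphism $G\to G'$ is a homeomorphism.
\item
A subgroup of $G'$ is Polish in the induced topology if and only if it is closed.
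\end{enumerate}
\end{prop}
For (1), note that a continuous homomorphism is uniformly continuous for the two-sided uniform structures, and that a Polish group is complete for this structure. Statement (2) is the open mapping theorem.

\end{document}
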